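\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\fO}{{\mathfrak O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\dd}{{\mathrm d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{Monochromatic progressions of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

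\begin{document}

\begin{abstract}
We prove that every $2$-colouring of the perfect squares contains infinitely many monochromatic non-trivial three-term arithmetic progressions. This is the two-colour case of a conjecture of Gyarmati and Ruzsa on $x^2+y^2=2z^2$. The result extends to every smooth rational conic that passes through $(1:1:1)$ and has no rational point on the coordinate lines. We also show that every set of multiplicative density greater than $1/2$ contains a non-trivial solution.
\end{abstract}

\maketitle

\section{Introduction}
A basic question of arithmetic Ramsey theory is which equations can be solved within one colour class. Call an equation \emph{$r$-Ramsey} if every $r$-colouring of $\N$ admits infinitely many monochromatic solutions in distinct integers, and \emph{Ramsey} if it is $r$-Ramsey for all $r$. By van der Waerden's theorem~\cite{vdW}, $x+y=2z$ is Ramsey. More generally, Rado~\cite{Rado} showed that $ax+by=cz$, with $a,b,c\in\N$, is Ramsey precisely when $c\in\{a,b,a+b\}$.

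The same criterion is expected to govern $ax^2+by^2=cz^2$, see~\cite[Conjecture~1]{Fra}. For $x^2+y^2=z^2$ this is a problem of Erd\H os and Graham. Its two-colour case was settled by Heule, Kullmann and Marek~\cite{HKM} with a computer search, and Leng~\cite{Leng} recently gave an analytic proof. Our subject is the other principal case,
$$x^2+y^2=2z^2,$$
which describes three squares in arithmetic progression. Gyarmati and Ruzsa~\cite{GR} conjectured that it is Ramsey. There is no Roth-type theorem to appeal to: Hisatsuga, Miyazaki, Pohoata and Yang~\cite{HMPY} showed that finitely many sets without non-trivial solutions can cover all of $\N$ except a set of arbitrarily small density. To the best of our knowledge the conjecture was open for two colours. Frantzikinakis, Klurman and Moreira~\cite{FKM2} could give \emph{two} of the variables the same colour in any finite colouring, but only assuming a conjecture of Elliott type. The difficulty is visible in the parametrisation.

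\medskip
\noindent\emph{Example 1.} The equation $ax^2+by^2=(a+b)z^2$ is solved by
$$x=s^2+2bst-abt^2,\qquad y=s^2-2ast-abt^2,\qquad z=s^2+abt^2.$$
If neither $a(a+b)$ nor $b(a+b)$ is a square, as for $a=b=1$, then all three forms are irreducible.

\subsection{Main results}
Call an integral quadratic form $C(x,y,z)$ \emph{admissible} if it is non-degenerate, $C(1,1,1)=0$, and $C$ has no non-zero rational zero with $xyz=0$. The irreducible cases of Example~1 are admissible.

\begin{theorem}\label{thm-main}
If $C$ is admissible, then $C(x,y,z)=0$ is $2$-Ramsey. In particular, every $2$-colouring of the squares contains infinitely many monochromatic non-trivial three-term arithmetic progressions.
\end{theorem}

The condition $C(1,1,1)=0$ cannot simply be dropped.

\medskip
\noindent\emph{Example 2.} In a primitive solution of $x^2+y^2=5z^2$, the number $z$ is odd and one of $x,y$ is $2\pmod 4$. Colouring $n$ by the parity of the exponent of $2$ in $n$ therefore leaves no monochromatic solution.

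\medskip
We deduce Theorem~\ref{thm-main} from a density statement. Write $A/x:=\{n\in\N:xn\in A\}$. A \emph{multiplicative density} is a finitely additive probability measure $\dd$, defined on all subsets of $\N$, with $\dd(A/x)=\dd(A)$ for all $A$ and $x$. Such densities exist because $(\N,\times)$ is commutative, and they vanish on finite sets.

\begin{theorem}\label{thm-density}
Let $C$ be admissible, $\dd$ a multiplicative density, $A_1,\dots,A_r\subseteq\N$ and $\delta>0$. There is a finitely supported random triple $(x_1,x_2,x_3)$ of distinct positive integers with $C(x_1,x_2,x_3)=0$ such that
$$\E\,\dd(A_l/x_i\cap A_l/x_j)\ge \dd(A_l)^2-\delta\qquad\mbox{for all $l$ and all $i\ne j$.}$$
\end{theorem}

As one distribution serves all three pairs, this gives information on triples.

\begin{corollary}\label{cor}
Let $C$ be admissible and $\dd$ a multiplicative density.
\begin{itemize}
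\item[(i)] For every colouring $\N=A_1\cup\dots\cup A_r$ and $\delta>0$, there is a zero $(x,y,z)$ of $C$ in distinct positive integers such that
$$\dd\{n: nx,ny,nz\mbox{ have the same colour}\}\ge \frac32\sum_l\dd(A_l)^2-\frac12-\delta.$$
\item[(ii)] Every $A\subseteq\N$ with $\dd(A)>1/2$ contains distinct $x,y,z$ with $C(x,y,z)=0$.
\end{itemize}
\end{corollary}

\begin{proof}
A triple contains three monochromatic pairs if it is monochromatic, and at most one otherwise. Averaging over the triples $(nx_1,nx_2,nx_3)$ given by Theorem~\ref{thm-density} proves~(i). If no such triple lies in $A$, then each has at most half as many pairs in $A$ as points in $A$. Hence $3\dd(A)^2\le\frac32\dd(A)$, proving~(ii).
\end{proof}

For $r=2$ the bound in (i) equals $\dd(A_1)^3+\dd(A_2)^3-\delta$, which is what a random colouring would give. It is at least $1/4-\delta$, so Theorem~\ref{thm-main} follows.

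\subsection{Remark}
The passage from two colours to pair correlations is the one used by Leng~\cite{Leng}, and the passage from pair correlations to multiplicative functions $f$ is due to Frantzikinakis and Host~\cite{FH}. One is left with averages of $f(Q(v))\overline{f(Q'(v))}$ for binary quadratic forms $Q,Q'$. The unconditional results of~\cite{FH,FKM1,FKM2,Leng} on arbitrary colourings need one of these forms to be reducible. Our main new ingredient, Proposition~\ref{prop-exp}, is an expansion estimate for irreducible forms.

Turning a correlation into a question about a graph of prime dilations goes back to Tao~\cite{Tao}, and Helfgott and Radziwi\l\l~\cite{HR} studied his graph by the trace method. Playing a trace bound against high multiplicity is an idea of Sarnak and Xue~\cite{SX}.

\subsection{Other related work}
Monochromatic solutions of $ax^2+by^2=cz^2$ were found by Frantzikinakis and Mountakis~\cite{FM} for colourings defined by pretentious multiplicative functions. We treat such functions by averaging over prescribed valuations, a device from~\cite{FKM1,FM}. For Rado's criterion over the squares in five or more variables, see Chow, Lindqvist and Prendiville~\cite{CLP}.

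\medskip
\noindent\textbf{Organisation.} Section~\ref{sec-overview} outlines the argument. Section~\ref{sec-exp} proves the expansion estimate, and Section~\ref{sec-pos} deduces Theorem~\ref{thm-density}. Section~\ref{sec-remarks} discusses what remains open.

\section{Overview of the methods}\label{sec-overview}
Parametrise the conic by forms $Q_1,Q_2,Q_3$. We want a random $v\in\Z^2$ for which the mean of $f(Q_i(v))\overline{f(Q_j(v))}$ has asymptotically non-negative real part, for every completely multiplicative $f$ of modulus $1$.

Each $Q_i$ is the norm form of a quadratic order acting on $\Z^2$. We take $v$ to be divisible by an element $\sigma_i$ of each order. The correlation of $Q_1$ and $Q_2$ then becomes a bilinear form on the graph joining $\sigma_1^{-1}v$ to $\sigma_2^{-1}v$. We lift this graph to matrices by writing $v=M\gamma$, where the vector $\gamma$ is short and $\det M$ is a product of many small primes. A step in the lifted graph exchanges a few primes of $\det M$ and leaves $\gamma$ fixed. To close up, a long walk must restore each prime $p$ \emph{and} the kernel of $M$ modulo $p$. This is so unlikely that the lifted graph has few large singular values (Lemma~\ref{lem-rank}).

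On the other hand, a function $F$ on $\Z^2$ has many lifts $M\mapsto F(M\gamma)$. If $F$ has no Fourier mass on the major arcs, they are almost orthogonal (Lemma~\ref{lem-orth}). Most of them then miss the large singular vectors, and the correlation is small.

If $f\circ Q_i$ does have mass on the major arcs, then $f$ resembles a Hecke character (Lemma~\ref{lem-hecke}), and the correlation is an Euler product. We choose the distribution of $v$ at small primes so that this product is small unless $f$ agrees with the characters at all but finitely many split primes. In that last case, keeping $v$ close to the trivial solution $(1,1,1)$ gives the required sign.

\section{Expansion}\label{sec-exp}
Fix an admissible form $C$; all constants may depend on it. The conic $C=0$ is parametrised by linearly independent rational quadratic forms $Q_1,Q_2,Q_3$ in $v=(s,t)$ with $Q_i(1,0)=1$. After rescaling $t$, they have integer coefficients. They are irreducible by admissibility. Thus $Q_i(v)$ is the norm of $\alpha_i(v):=s+t\theta_i$, where $\theta_i$ is an integer of a quadratic field $K_i$.

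Through $\alpha_i$, the order $\cO_i:=\Z[\theta_i]$ acts on $\Z^2$ by integer matrices, and
$$Q_i(\sigma v)=\det\sigma\cdot Q_i(v)\qquad(\sigma\in\cO_i).$$
We say that $\sigma$ \emph{divides} a vector or a lattice if the latter lies in $\sigma\Z^2$. A prime is \emph{good} if it does not divide the (non-zero) discriminant of $Q_1Q_2Q_3(s,1)$. Two units of $\cO_i/d\cO_i$ are \emph{proportional} if their ratio lies in $\Z/d\Z$.

Let $p$ be good and $i\ne j$. If $\pi\in\cO_j$ has determinant $p$, then its image and kernel modulo $p$ are lines on which $Q_j$ vanishes. As $Q_i$ does not vanish there, each is spanned by a unit of $\cO_i/p\cO_i$. Consequently:
\begin{itemize}
\item[$(\ast)$] \emph{a unit $\sigma$ of $\cO_i/p\cO_i$ is determined up to proportionality by either of the lines $\sigma^{-1}\operatorname{im}\pi$ and $\sigma^{-1}\ker\pi$.}
\end{itemize}

Let $N$ be a large integer and $V$ the set of primitive vectors in $[N/2,2N]\times[-N,N]$. Write $e(x)=e^{2\pi ix}$ and $\widehat F(\beta)=\sum_uF(u)e(-\beta\cdot u)$. The \emph{major arcs} $\fM(\Delta)\subseteq(\R/\Z)^2$ consist of the points within $\Delta/N$ of a point of order at most $\Delta$. Let $\Pi_\Delta$ be the projection of $\ell^2(\Z^2)$ that restricts $\widehat F$ to $\fM(\Delta)$.

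\begin{proposition}\label{prop-exp}
Let $W\in\N$ and $0<\varepsilon,\eta<10^{-3}$. There is a fixed power $S$ of $\log N$ such that for all large $N$ there are finite non-empty sets $\Sigma_i\subset\cO_i$ with the following properties, where $\sigma_i$ denotes an element of $\Sigma_i$.
\begin{itemize}
\item[(a)] We have $\sigma_i\equiv1\pmod W$ and $\sigma_i/\sqrt S=1+o(1)$. The integer $\det(\sigma_1\sigma_2\sigma_3)$ is squarefree and has no prime factor below $\frac12\sqrt{\log N}$.
\item[(b)] Let $i\ne j$, and let $F,G,c$ be complex functions bounded by $1$, with $F$ supported in $[-3N,3N]^2$. For independent uniform $\sigma_1,\sigma_2,\sigma_3$, put
$$\mathcal B:=\frac{S^2}{N^2}\,\E\, c(\sigma_i,\sigma_j)\sum_{v:\ \sigma_1,\sigma_2,\sigma_3\mid v}(1_VF)(\sigma_i^{-1}v)\,\overline{(1_VG)(\sigma_j^{-1}v)}.$$
Then $|\mathcal B|\ll\varepsilon+\varepsilon^{-9}N^{-1}\|\Pi_{N^{111\eta}}F\|_2$, with a constant depending only on $C$.
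\end{itemize}
\end{proposition}

In the proof we use the constants
$$h:=\lceil240\eta^{-1}\log(1/\varepsilon)\rceil,\qquad a:=\lceil100h/\eta\rceil,\qquad m:=4a^2$$
and the parameters
$$L:=\log\log N,\qquad R:=(\log N)^{1/2},\qquad P:=(\log N)^{4/\eta},\qquad S:=P^hR^m,$$
$$k:=\Big\lfloor\frac{(1-\eta)\log N}{h\log P}\Big\rfloor,\qquad n:=\Big\lfloor\frac R{L^2}\Big\rfloor,\qquad n':=\Big\lfloor\frac P{kL^2}\Big\rfloor,\qquad D:=(2P)^{3h}.$$
Note that $R^a\ge D^4$. Throughout this section $N\to\infty$ with $W,\varepsilon,\eta$ fixed, and the constants in $\ll$ depend only on $C$. We write $X\lessapprox Y$ if $X\le L^{\kappa}Y$ for some $\kappa=\kappa(W,\varepsilon,\eta)$.

\subsection{Pools of primes}
By the Hecke--Mitsui prime number theorem~\cite{Mit}, for fixed $\delta>0$ and large $X$ there are $\gg_{\delta,W}X/\log X$ elements $\pi\in\cO_i$ of prime determinant with $\pi\equiv1\pmod W$ and $\|\pi/\sqrt X-1\|\le\delta$. Each prime arises from $O(1)$ of them. We let $\delta\to0$ so slowly that for $X\in\{R,P\}$ at least $X/L^{3/2}$ primes arise.

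For each \emph{type} $i\in\{1,2,3\}$, choose among these elements of $\cO_i$
\begin{itemize}
\item $m$ \emph{small pools}, each with $n$ elements of determinant $(1+o(1))R$;
\item $hk$ \emph{large pools}, each with $n'$ elements of determinant $(1+o(1))P$, arranged in $h$ groups of $k$ pools.
\end{itemize}
We take all the determinants to be distinct, and speak of the \emph{small} and \emph{large primes} of type $i$. A \emph{selection} of type $i$ is a choice of one pool from each of the $h$ groups. Let $\Sigma_i$ consist of the products $\sigma_i=\pi_i\tau_i$, where $\pi_i$ has one factor from each pool of some selection, and $\tau_i$ has one factor from each small pool. Then $|\Sigma_i|=(kn')^hn^m$, and (a) holds.

\begin{lemma}\label{lem-equi}
The pools can be chosen so that the following holds. Let $d$ be a product of distinct small or large primes not of type $i$, and let $x$ be a unit of $\cO_i/d\cO_i$. The probability that a uniform $\tau_i$ is proportional to $x$ modulo $d$ is
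\begin{itemize}
\item[(i)] $\lessapprox1/d$ if $d\le2RD$, even when one factor of $\tau_i$ is fixed;
\item[(ii)] $(1+o(1))/d$ if $d$ is a product of at most $3h$ large primes.
\end{itemize}
\end{lemma}

\begin{proof}
A product of $m-1$ of the factors is uniform on $n^{m-1}$ points in a box of side $O(R^{(m-1)/2})$, and $R^{(m-1)/2}\ge d$. Proportionality confines it to a lattice of index $d$. This gives (i).

For (ii), choose the small pools first, and let $\mathcal R$ be one of them. Consider the primitive multiplicative characters $\chi$ of $\cO_i$ whose conductor divides a squarefree $d\le D$ with all prime factors in $[P/2,2P]$. By Gauss sums and orthogonality, $\sum_\chi|\sum_yc_y\chi(y)|^2$ is at most the corresponding sum over all additive characters of order at most $D$. These are $D^{-2}$-separated. For $c_y$ supported in a box of side $X$, the two-dimensional large sieve~\cite{Hux} bounds this sum by $O((X+D^2)^2\sum|c_y|^2)$. Applied to products of $a$ elements of $\mathcal R$, it gives
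$$\sum_\chi\big|\E_{\pi\in\mathcal R}\chi(\pi)\big|^{2a}\ll(R^a+D^4)\,a!\,n^{-a}\lessapprox1.$$
So only $\lessapprox R^{1/2}$ characters have mean larger than $R^{-1/4a}$ in modulus on some small pool. Choose the large pools avoiding the primes that lie under their conductors. For $d$ as in (ii), every non-trivial character modulo $d$ now satisfies $|\E\chi(\tau_i)|\le R^{-m/4a}\le D^{-4}$. Hence $\tau_i$ is asymptotically uniform on the at most $D^2$ units modulo $d$. These form $\prod_{p\mid d}(p\pm1)=(1+o(1))d$ proportionality classes.
\end{proof}

\subsection{Almost orthogonality}
For $F$ as in Proposition~\ref{prop-exp}, write $\Pi=\Pi_{N^{111\eta}}$ and
$$F^\sharp:=1_V\Pi F,\qquad F^\flat:=1_V(F-\Pi F).$$

\begin{lemma}\label{lem-orth}
Let $\Gamma$ be a set of primitive vectors of length $N^{\eta+o(1)}$, and let $H=N^{1-\eta+o(1)}$. For all complex numbers $x_\gamma$,
$$\sum_{A\in M_2(\Z),\ \|A\|\le H}\Big|\sum_{\gamma\in\Gamma}x_\gamma F^\flat(A\gamma)\Big|^2\le N^{4-4\eta+o(1)}\sum_{\gamma\in\Gamma}|x_\gamma|^2.$$
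\end{lemma}

\begin{proof}
Put $\Delta=N^{3\eta}$ and $T=\Delta^{12}$. We first show that
\begin{equation}\label{eq-minor}
|\widehat{F^\flat}(\beta)|\ll N^2\Delta^{-6}\qquad\mbox{for }\beta\in\fM(\Delta).
\end{equation}
We have $1_V=\sum_d\mu(d)g_d$, where $g_d$ is the indicator of the points of $d\Z^2$ in the box defining $V$. The part with $d>T$ has squared norm $\ll N^2\sum_{d,d'>T}[d,d']^{-2}\ll N^2/T$. For $d\le T$, the function $\widehat{g_d}$ is a product of two Dirichlet kernels, and its squared norm outside $\fM(T^3)$ is $\ll N^2/T^3$. Thus $\|(1-\Pi_{T^3})1_V\|_2\ll NT^{-1/2}$. Since $\fM(\Delta)+\fM(T^3)\subseteq\fM(N^{111\eta})$, Parseval's identity and Cauchy--Schwarz give~\eqref{eq-minor}.

Let $\Psi\ge0$ be a Schwartz function on $M_2(\R)$ that is at least $1$ on the unit ball and has compactly supported Fourier transform. It suffices to bound the absolute row sums of
$$\mathcal G(\gamma,\gamma'):=\sum_A\Psi(A/H)F^\flat(A\gamma)\overline{F^\flat(A\gamma')}.$$
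Given $A\gamma$, each row of $A$ lies in a progression with step of length $|\gamma|$. Hence $|\mathcal G(\gamma,\pm\gamma)|\ll(H/|\gamma|)^2\|F^\flat\|_2^2\le N^{4-4\eta+o(1)}$.

For $\gamma'\ne\pm\gamma$, write both factors as Fourier integrals, with variables $\beta,\beta'$. By Poisson summation, the sum over $A$ is $O(H^4)$, and it vanishes unless $\gamma_l\beta-\gamma'_l\beta'=O(1/H)$ modulo $\Z^2$ for $l=1,2$. Eliminating one variable, we find that $\det(\gamma,\gamma')\beta$ and $\det(\gamma,\gamma')\beta'$ are within $N^{2\eta-1+o(1)}$ of $\Z^2$. So $\beta,\beta'\in\fM(\Delta)$, a set of measure $\ll\Delta^5/N^2$. By~\eqref{eq-minor}, $|\mathcal G(\gamma,\gamma')|\ll H^4\Delta^{-2}$. This suffices, as $|\Gamma|\le\Delta$.
\end{proof}

\subsection{Lifting to matrices}
By symmetry we take $(i,j)=(1,2)$. We fix $\pi_3$ and bound $\mathcal B$ conditionally on this choice; from now on $\sigma_3=\pi_3\tau_3$.

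Let $b:=2hk$ be the number of large pools of types $1$ and $2$. Let $\cQ$ be the set of products of one prime from each of these pools and an arbitrary set of small primes of types $1$ and $2$. The product of all small primes is $N^{o(1)}$, and so is $L^b$. Therefore
\begin{equation}\label{eq-sizes}
P^b=N^{2-2\eta+o(1)},\qquad k^b\le N^{\eta/2},\qquad |\cQ|=n'^bN^{o(1)}\ge N^{2-5\eta/2-o(1)}.
\end{equation}
Every $q\in\cQ$ satisfies $q=N^{2-2\eta+o(1)}$ and $\sum_{p\mid q}1/p=o(1)$. For $l=1,2$, let $\cQ_l$ be the set of integers of the form $q/\det\sigma_l$ with $q\in\cQ$. Then $|\cQ_l|=(k/n')^h|\cQ|$.

A \emph{configuration} is a tuple $(\sigma_1,\sigma_2,\tau_3,q,v)$ such that $\det(\sigma_1\sigma_2)$ divides $q\in\cQ$, all three $\sigma_l$ divide $v$, and $\sigma_1^{-1}v,\sigma_2^{-1}v\in V$. As $\det\sigma_1$ and $\det\sigma_2$ are coprime, $v$ is then primitive. The number of choices of $q$ is always $|\cQ|n'^{-2h}2^{-2m}$. Hence
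\begin{equation}\label{eq-config}
\mathcal B=\frac1Z\sum_{\text{configurations}}c(\sigma_1,\sigma_2)F(\sigma_1^{-1}v)\overline{G(\sigma_2^{-1}v)},
\end{equation}
where $Z$ is $N^2/S^2$ times the number of tuples $(\sigma_1,\sigma_2,\tau_3,q)$. Explicitly,
$$Z=N^2|\cQ_1|k^h\cD,\qquad\mbox{where}\quad\cD:=2^{-2m}n'^hn^{3m}S^{-2}.$$

Fix a reduced basis of every lattice $\Lambda\subseteq\Z^2$, and let $M=M(\Lambda)$ be the matrix with these columns. A \emph{link} is a triple $(\sigma_1,\sigma_2,\Lambda)$ such that $\Lambda$ has index $q\in\cQ$ and is divisible by $\sigma_1$ and $\sigma_2$. Its \emph{ends}, of types $1$ and $2$, are the integer matrices $A=\sigma_1^{-1}M$ and $B=\sigma_2^{-1}M$. A primitive vector lies in exactly one lattice of each squarefree index. So a configuration determines a link, and a primitive vector $\gamma$ with $v=M\gamma$.

Given a primitive $\gamma$, call a link \emph{$\gamma$-clean} if
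\begin{itemize}
\item[(C1)] $\Lambda$ has no non-zero vector shorter than $\varepsilon\sqrt q$;
\item[(C2)] the only elements of the small pools of types $1,2$ dividing $\Lambda$ are the factors of $\tau_1,\tau_2$, and there is exactly one $\tau_3$ with $\pi_3\tau_3\mid M\gamma$.
\end{itemize}
A $\gamma$-clean link is a \emph{$\gamma$-edge} if in addition
\begin{itemize}
\item[(C3)] for $l=1,2$, at most $\cD/\varepsilon$ of the $\gamma$-clean links share both its end of type $l$ and its selection of type $3-l$.
\end{itemize}
These notions depend only on $\gamma$ modulo $\det\pi_3$ and modulo the small primes of type~$3$. So, as $\gamma$ varies, \emph{only $N^{o(1)}$ different edge sets occur}.

\begin{lemma}\label{lem-prune}
For all but $O(\varepsilon Z)$ configurations, the associated link is a $\gamma$-edge.
\end{lemma}

\begin{proof}
For (C1) and (C2), fix $(\sigma_1,\sigma_2,\tau_3,q)$. If (C2) fails, then a further element of a small pool divides $v$. This leaves $\ll(mn/R)N^2/S^2=o(N^2/S^2)$ vectors $v$.

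Put $\Lambda_0=\sigma_1\Z^2\cap\sigma_2\Z^2$ and $q'=q/\det(\sigma_1\sigma_2)$. A vector $x\in\Lambda_0$ lies in at most $\sum_{d\mid q',\,x\in d\Lambda_0}d$ sublattices of $\Lambda_0$ of index $q'$. Hence the number of $\Lambda$ violating (C1) is
$$\ll\sum_{d\mid q'}d\Big(\frac{\varepsilon^2q'}{d^2}+\frac{\sqrt q}d\Big)\ll\varepsilon^2q'.$$
A planar lattice of covolume $X$ has $O(1+r^2/X)$ primitive vectors of length at most $r$. Applied to $\Lambda\cap\sigma_3\Z^2$, this leaves $O(N^2/q)$ vectors $v$ for each $\Lambda$, and $O(\varepsilon^2N^2/S^2)$ in all.

We treat (C3) for $l=1$, the other case being symmetric. For $u\in V$, $q_1\in\cQ_1$ and a selection $I$ of type $2$, let $\deg(u,q_1,I)$ count the triples $(\sigma_1,\sigma_2,\tau_3)$ such that
$$q_1\det\sigma_1\in\cQ,\qquad\det\sigma_2\mid q_1,\qquad\sigma_2\mbox{ has selection }I,\qquad\sigma_2,\sigma_3\mid\sigma_1u.$$
The count in (C3) is at most $\deg(A\gamma,|\det A|,I)$, and at most $\deg(u,q_1,I)$ configurations give rise to any one $(u,q_1,I)$. It is therefore enough to prove
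\begin{equation}\label{eq-second}
\sum_{u,q_1,I}\deg(u,q_1,I)^2\ll\cD Z.
\end{equation}
Fix $I$ and the large primes of $q_1$. This determines $\pi_2$ and leaves $n'^hn^{3m}$ candidate triples. Take two candidates, distinguishing the second by dashes. Let $s$ be the number of small primes they share, and put $d=\gcd(\det\sigma_2\sigma_3,\det\sigma_2'\sigma_3')$. A proportion at most $2^{s-4m}$ of the choices for the small primes of $q_1$ suits both. Each candidate confines the primitive vector $u$ to a line modulo each of its primes of types $2$ and $3$. By $(\ast)$, these conditions are incompatible unless $\sigma_1,\sigma_1'$ are proportional modulo $d$, in which case they leave $O(N^2S^{-4}d)$ vectors $u$. So~\eqref{eq-second} follows if, for two independent uniform candidates,
$$\E\big[2^s\,d\,\mathbf 1(\sigma_1,\sigma_1'\mbox{ are proportional modulo }d)\big]\ll1.$$
Let $d_0=\det(\pi_2\pi_3)$, which divides $d$. The case $s=0$ contributes at most $1+o(1)$, by Lemma~\ref{lem-equi}(ii). If $d=d_0$ and $s>0$, then $\tau_1,\tau_1'$ share a factor, and Lemma~\ref{lem-equi}(i) bounds the contribution by $\lessapprox1/n$. If $d\ne d_0$, we apply Lemma~\ref{lem-equi}(i) modulo $d_0r$ for a small prime $r\mid d$. As $\E d\lessapprox d_0$, this case contributes $\lessapprox1/R$.
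\end{proof}

\subsection{Large singular values are rare}
Let $T_\gamma$ be the matrix whose $(A,B)$ entry is the sum of $\overline{c(\sigma_1,\sigma_2)}/(k^h\cD)$ over the $\gamma$-edges with ends $A,B$. By (C3), its absolute row and column sums are at most $1/\varepsilon$, so $\|T_\gamma\|\le1/\varepsilon$.

\begin{lemma}\label{lem-rank}
At most $N^{\eta+o(1)}$ singular values of $T_\gamma$ exceed $\varepsilon^9$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil6k\log P\rceil$. The trace of $(T_\gamma T_\gamma^*)^\ell$ is at most $(k^h\cD)^{-2\ell}$ times the number of closed walks $e_0,e_1,\dots,e_{2\ell}=e_0$ of $\gamma$-edges. Here $e_{t-1}$ and $e_t$ share an end $A_t$, of type $1$ for odd $t$ and of type $2$ for even $t$. Let $M_t$ be the basis matrix of $e_t$. Then $M_t=\sigma^{(t)}A_t$, and \emph{step $t$} is the choice of the multiplier $\sigma^{(t)}$. The large pools not represented in $\det A_t$ form a selection $I_t$, and we say that step $t$ \emph{refills} them. Put $I_{2\ell+1}=I_1$.

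Fix $e_0$ and $I_1,\dots,I_{2\ell}$. By (C2), the edge $e_t$ is determined by $A_t$, $\sigma^{(t)}$ and $I_{t+1}$. By (C3), each step can be made in at most $\cD/\varepsilon$ ways. Let $U$ be the set of pools refilled at least twice. We show that each pool of $U$ imposes two extra conditions on the walk.

Let $t'<t$ be the last two steps refilling such a pool. Let $p$ be its prime dividing $\det M_0$, and $\pi$ the corresponding element. After step $t$, the basis matrix is only multiplied on the left by matrices invertible modulo $p$. Hence $\sigma^{(t)}$ has the factor $\pi$, and $\ker M_t=\ker M_0$ modulo $p$. There are two cases.

\smallskip
\noindent\emph{Case 1. $\sigma^{(t')}$ also has the factor $\pi$.} Then two large factors are prescribed.

\smallskip
\noindent\emph{Case 2. It does not.} Then $M_{t-1}$ is invertible modulo $p$. We have $M_t=\sigma^{(t)}\sigma^{-1}M_{t-1}$, where $\sigma$ commutes with $\sigma^{(t)}$ and is invertible modulo $p$. So $\ker M_t=M_{t-1}^{-1}\ker\pi$, which gives
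$$(\sigma^{(t-1)})^{-1}\ker\pi=A_{t-1}\ker M_0\pmod p.$$
By $(\ast)$, this prescribes $\sigma^{(t-1)}$ up to proportionality modulo $p$, in terms of $e_0$ and the earlier steps. Note that $p\nmid\det A_{t-1}$.

\smallskip
Fix the case for each pool of $U$. Consider a step $t$ with $j_1$ prescribed factors and $j_2\le h$ prescribed proportionalities. The large part of $\sigma^{(t)}$ can be chosen in at most $n'^{h-j_1}$ ways. The $h$ large elements specified by $I_{t+1}$ and $\det A_t$ must divide $\sigma^{(t)}A_t\Z^2$, and $\pi_3$ must divide $\sigma^{(t)}A_t\gamma$. Modulo the respective primes, $A_t$ has rank one and $A_t\gamma\ne0$. So $(\ast)$ prescribes $\sigma^{(t)}$ up to proportionality modulo $2h$ further large primes. By Lemma~\ref{lem-equi}(i), the number of ways to make the step is
$$\lessapprox n'^{h-j_1}n^mP^{-2h-j_2}\lessapprox\cD\,n'^{-j_1-j_2}.$$
We use this bound when $j_1+j_2>0$, and $\cD/\varepsilon$ otherwise. Summing over the cases, there are at most $(\cD/\varepsilon)^{2\ell}\rho^{|U|}$ walks, for some $\rho$ with $P^{-2}\le\rho\lessapprox n'^{-2}$.

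There are at most $N^{o(1)}(n'P)^b$ choices of $e_0$, and $k^{2h\ell}$ sequences of selections. Thus
$$\operatorname{tr}(T_\gamma T_\gamma^*)^\ell\le N^{o(1)}(n'P)^b\,\varepsilon^{-2\ell}\,\E\rho^{|U|},$$
where the $I_t$ are now independent and uniform. If $X$ is the total number of refills of a given set of $j$ pools, then this set misses $U$ with probability at most $2^j\E2^{-X}\le2^je^{-\ell j/2k}\le(2P^{-3})^j$. Therefore
$$\E\rho^{|U|}\le\rho^b(1+2\rho^{-1}P^{-3})^b\ll\rho^b.$$
By~\eqref{eq-sizes}, the trace is at most $\varepsilon^{-2\ell}k^bN^{o(1)}\le\varepsilon^{-2\ell}N^{\eta/2+o(1)}$. So at most $\varepsilon^{-20\ell}N^{\eta/2+o(1)}$ singular values exceed $\varepsilon^9$. Finally, $\ell\le6h^{-1}\log N+1$, and the choice of $h$ gives $\varepsilon^{-20\ell}\le N^{\eta/2+o(1)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-exp}}
Under (C1), we have $\|M\|\ll\sqrt q/\varepsilon$ and $\|M^{-1}\|\ll1/(\varepsilon\sqrt q)$. Hence the vectors $\gamma=M^{-1}v$ lie in a set $\Gamma$ as in Lemma~\ref{lem-orth}, and every end satisfies $\|A\|\ll|\det A|^{1/2}/\varepsilon\le N^{1-\eta+o(1)}$. A lattice with such a basis has minimal distance $\gg\varepsilon|\det A|^{1/2}$, so by packing it has $O(\varepsilon^{-8})$ such bases.

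For a function $g$ supported on $V$, let $g_\gamma(A):=g(A\gamma)$, where $A$ ranges over the ends, of a given type, of links satisfying (C1). Each $u\in V$ lies in exactly $|\cQ_l|$ lattices with index in $\cQ_l$. Thus
\begin{equation}\label{eq-lift}
\sum_{\gamma\in\Gamma}\|g_\gamma\|_2^2\ll\varepsilon^{-8}|\cQ_1|\,\|g\|_2^2.
\end{equation}
A $\gamma$-edge with $A\gamma,B\gamma\in V$ comes from exactly one configuration with $v=M\gamma$. So~\eqref{eq-config} and Lemma~\ref{lem-prune} give
$$\mathcal B=\frac1{N^2|\cQ_1|}\sum_{\gamma\in\Gamma}\big\langle(1_VF)_\gamma,\,T_\gamma(1_VG)_\gamma\big\rangle+O(\varepsilon).$$
Let $T_\gamma'$ be the part of the singular value decomposition of $T_\gamma$ with singular values above $\varepsilon^9$. By~\eqref{eq-lift}, replacing $T_\gamma$ with $T'_\gamma$ costs $O(\varepsilon)$. Now write $1_VF=F^\sharp+F^\flat$. By~\eqref{eq-lift} again, $F^\sharp$ contributes $O(\varepsilon^{-9}N^{-1}\|\Pi F\|_2)$.

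There are only $N^{o(1)}$ different matrices $T'_\gamma$. By Lemma~\ref{lem-rank}, their ranges span a space of dimension at most $N^{\eta+o(1)}$. Let $\operatorname{pr}$ be the orthogonal projection onto it. Applying the dual form of Lemma~\ref{lem-orth} to each vector of an orthonormal basis, and then~\eqref{eq-sizes}, we obtain
$$\sum_{\gamma\in\Gamma}\|\operatorname{pr}F^\flat_\gamma\|_2^2\le N^{4-3\eta+o(1)}\le N^{-\eta/2+o(1)}\cdot N^2|\cQ_1|.$$
Hence $F^\flat$ contributes $o(1)$, and the proposition is proved.

\section{Positivity of correlations}\label{sec-pos}
We now prove Theorem~\ref{thm-density}. Throughout, $f$ is a completely multiplicative function of modulus $1$, extended to $\Z$ as an even function with $f(0)=0$. Fix a smooth $\Phi:\R^2\to[0,1]$ that is supported in $[1/4,3]\times[-3,3]$ and equals $1$ on $[1/2,2]\times[-1,1]$. Put
$$F_{i,N}(u):=f(Q_i(u))\Phi(u/N).$$
A \emph{Hecke character} of $K_i$ is a continuous unitary character $\xi$ of its idele class group. We say that it has \emph{height at most $z$} if it is trivial on the finite unit ideles congruent to $1$ modulo some positive integer $d\le z$, and the derivative of its archimedean part at $1$ has norm at most $z$. Characters of bounded height are equicontinuous, so they form a relatively compact set.

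\subsection{Major arcs and Hecke characters}
The proof of the next lemma uses a vector-valued form of Elliott's dual Tur\'an--Kubilius inequality~\cite{Ell}. Let $\fO$ be the ring of integers of $K_i$, and $c=[\fO:\cO_i]$.

\begin{lemma}\label{lem-hecke}
Let $\kappa>0$, let $Y$ be large in terms of $\kappa$, and let $1\le\Delta\le Y^{1/100}$. Suppose that the integers $N\in[Y,Y^2]$ with $\|\Pi_\Delta F_{i,N}\|_2\ge\kappa N$ have reciprocal sum at least $\kappa\log Y$. Then some Hecke character $\xi$ of $K_i$ of height $O_\kappa(\Delta)$ satisfies
$$\sum_{(c\Delta)^2<\Nm\fp\le Y^{1/10}}\frac{|f(\Nm\fp)-\xi(\fp)|^2}{\Nm\fp}\ll_\kappa1.$$
\end{lemma}

\begin{proof}
Identify $K_i\otimes\R$ with $\R^2$ through $\alpha_i$. For an integral finite idele $x$, let $f(x)$ be the value of $f$ at the norm of the ideal generated by $x$. For an idele $y=(y_\infty,y_0)$, an additive character $\chi$ of $\widehat\fO=\prod_\fp\fO_\fp$ and $\beta\in\R^2$, set
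$$\Theta_{\chi,\beta}(y):=|y|\sum_{\alpha\in K_i^*:\ \alpha y_0\in\widehat\fO}f(\alpha y_0)\chi(\alpha y_0)\Phi(\alpha y_\infty)e(\beta\cdot\alpha y_\infty).$$
This depends only on the idele class of $y$.

Let $|y|=1/X$ with $X$ large. The points $\alpha y_\infty$, together with $0$, form a lattice of covolume $\asymp1/X$. Its minimal distance is $\gg X^{-1/2}$, since $|\Nm(\alpha y_\infty)|\ge|y|$. In the dual torus, points of order at most $X^{1/5}$ are therefore $\gg X^{1/10}$ apart. Parseval's identity gives
\begin{equation}\label{eq-parseval}
\sum_{\operatorname{ord}\chi\le X^{1/5}}\int_{|\beta|\le X^{1/20}}|\Theta_{\chi,\beta}(y)|^2\,d\beta\ll1.
\end{equation}
Regard $\Theta(y)$ as an $L^2$ function of $(\chi,\beta)$ on the range $\operatorname{ord}\chi\le c\Delta$, $|\beta|\le2\Delta$. For $|y|\le Y^{-9/10}$ we have $\|\Theta(y)\|\ll1$. The same argument with other smooth weights shows that the invariant first derivatives of $\Theta$ in $y_\infty$ have norm $O(\Delta)$.

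Let $\fp$ be in the range of the lemma, and $\varpi$ a uniformiser at $\fp$. The characters of order at most $c\Delta$ are trivial on $\fO_\fp$. So the terms of $\Theta(y)$ with $\fp\mid\alpha y_0$ sum to $f(\Nm\fp)\Theta(y/\varpi)/\Nm\fp$. Detecting this divisibility by the additive characters $\chi'$ modulo $\fp$, we get
$$f(\Nm\fp)\Theta_{\chi,\beta}(y/\varpi)-\Theta_{\chi,\beta}(y)=\sum_{\chi'\ne1}\Theta_{\chi\chi',\beta}(y).$$
As $\chi,\fp,\chi'$ vary, the products $\chi\chi'$ are distinct. By Cauchy--Schwarz and~\eqref{eq-parseval},
\begin{equation}\label{eq-elliott}
\sum_\fp\frac1{\Nm\fp}\|f(\Nm\fp)\Theta(y/\varpi)-\Theta(y)\|^2\ll1\qquad\mbox{for }|y|\le1/Y.
\end{equation}

Next let $y_N=(1/N,1)$. An additive character of $\cO_i$ of order at most $\Delta$, extended by zero to $\fO$, is the average of its $c$ extensions to characters of $\fO$. Hence
$$N^{-2}\|\Pi_\Delta F_{i,N}\|_2^2\le\sum_{\operatorname{ord}\chi\le c\Delta}\int_{|\beta|\le\Delta}|\Theta_{\chi,\beta}(y_N)|^2\,d\beta.$$
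Multiplying $y_N$ by a finite unit idele permutes the $\chi$. Multiplying it by an archimedean element $1+O(\delta)$ changes the variable $\beta$ by a linear map near the identity, and alters the weight by $O(\delta)$. By Parseval, the latter has effect $O(\delta)$ on the norm. So for each $N$ in the hypothesis, $\|\Theta\|\gg\kappa$ on the translate by $y_N$ of a neighbourhood of $1$ depending only on $\kappa$. These translates cover Haar measure $\gg_\kappa\log Y$.

Let $\Xi(y)=\vartheta(\log|y|/\log Y)\Theta(y)$, where $\vartheta$ is a fixed smooth function supported in $[-5,-1]$ and equal to $1$ on $[-9/2,-3/2]$. In $L^2$ of the idele class group we have $\|\Xi\|^2\gg_\kappa\log Y$, while the first derivatives of $\Xi$ have squared norm $O(\Delta^2\log Y)$. By~\eqref{eq-elliott} and the bound $\sum_\fp(\log\Nm\fp/\log Y)^2/\Nm\fp\ll1$,
$$\sum_\fp\frac1{\Nm\fp}\|f(\Nm\fp)\Xi(\cdot/\varpi)-\Xi\|^2\ll\log Y.$$
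Choose a Hecke character $\xi$ with density proportional to $\|\widehat\Xi(\xi)\|^2$. It is trivial on the units congruent to $1$ modulo some $d\le c\Delta$, because each coordinate of $\Xi$ is invariant under such a group. By Plancherel's theorem, both the sum in the lemma and $\Delta^{-2}$ times the squared derivative of $\xi_\infty$ have expectation $O_\kappa(1)$. Some $\xi$ makes both $O_\kappa(1)$.
\end{proof}

\subsection{Local integrals}
Let $i\ne j$. For a place $p\le\infty$ of $\Q$, put $\mathbf G_p:=(K_i\otimes\Q_p)^*\times(K_j\otimes\Q_p)^*$. For a unitary character $\psi$ of $\mathbf G_p$ and $v\in\Q_p^2$, write $\psi(v)$ for $\psi(\alpha_i(v),\alpha_j(v))$, which is defined almost everywhere.

\begin{lemma}\label{lem-local}
Let $\mu$ be an absolutely continuous probability measure on $\Q_p^2$.
\begin{itemize}
\item[(i)] For $\varepsilon>0$, the characters with $|\int\psi\,d\mu|\ge\varepsilon$ form a compact set.
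\item[(ii)] If $p$ is a good prime, $\mu$ is uniform on the primitive vectors of $\Z_p^2$ and $\psi$ is ramified, then $|\int\psi\,d\mu|\ll p^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the map $(v_1,\dots,v_4)\mapsto\prod_l(\alpha_i(v_l),\alpha_j(v_l))$. Over an algebraic closure its coordinates are $\prod_l(s_l+t_l\theta)$, where $\theta$ runs over the four distinct conjugates of $\theta_i$ and $\theta_j$. Their logarithmic derivatives in $s_1,\dots,s_4$ form the matrix $(1/(s_l+t_l\theta))$, which is invertible almost everywhere by Cauchy's determinant formula. So the image of $\mu$ in $\mathbf G_p$ has an absolutely continuous fourth convolution power. Now (i) follows from the Riemann--Lebesgue lemma.

For (ii), discard the $v$ with $p\mid tQ_i(v)Q_j(v)$, which have measure $O(1/p)$. Let $r\ge1$ be least such that $\psi$ is trivial on the units congruent to $1$ modulo $p^r$. Suppose that $r=1$. Weil's bound, in the form given by Katz~\cite{Katz}, states that if $g\in\F_p[X]$ is squarefree and $\chi$ is a non-trivial character of $(\F_p[X]/(g))^*$, extended by zero, then $|\sum_{s\in\F_p}\chi(s+X)|\le(\deg g-1)\sqrt p$. Apply it for each $t$, with $g$ the product of the minimal polynomials of $t\theta_i$ and $t\theta_j$.

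If $r\ge2$, then replacing $s$ by $s+p^{r-1}x$ multiplies $\psi(v)$ by $e(x\varphi(v)/p)$, where
$$\varphi(v)=\operatorname{Tr}\frac{c_i}{s+t\theta_i}+\operatorname{Tr}\frac{c_j}{s+t\theta_j}\pmod p$$
for some $c_l\in\cO_l/p\cO_l$, not both zero. For fixed $t$ the four possible poles are distinct, so $\varphi$ vanishes for at most three residues $s$. All other residues contribute zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-density}}
We construct a random primitive vector $v$ and take $x_i=Q_i(v)$. The parameters
$$w_0,\quad w,\quad 1/\varepsilon,\quad\lambda,\quad J,\quad Y$$
are integers, each large in terms of the previous ones. In particular, all primes above $w_0$ are good. Implied constants may now depend on $w_0$ and $w$, and $o(1)$ refers to $Y\to\infty$.

\subsubsection{Construction}
Let $\mu_\infty$ be uniform on $\Omega:=[1,1+1/w_0]\times[0,1/w_0]$. Define probability measures $\mu_p$ on the primitive vectors of $\Z_p^2$ as follows.
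\begin{itemize}
\item If $p\le w_0$, take $v$ uniform subject to $v\equiv(1,0)\pmod{p^{w_0}}$.
\item If $w_0<p\le w$, choose uniformly one of the at most six pairs $(l,\fp)$ with $\fp$ an ideal of $K_l$ of norm $p$. Choose $r\in\{1,\dots,w\}$ uniformly, and take $v$ uniform subject to $\fp^r\,\|\,\alpha_l(v)$.
\item If $p>w$, or if there is no such pair, take $v$ uniform.
\end{itemize}
The product $\omega(v)$ of their densities with respect to the uniform measures is periodic. Let $W$ be a period divisible by all primes up to $w$.

Put $Y_t=Y^{2^t}$, $\Delta=Y^{1/100}$ and $\eta=2^{-J}/12000$. Choose $t\in\{0,\dots,J-1\}$ uniformly, and then an integer $N\in[Y_t,Y_{t+1})$ with probability proportional to $1/N$. Note that $N^{111\eta}\le\Delta$. Choose $\sigma_1,\sigma_2,\sigma_3$ independently and uniformly from the sets given by Proposition~\ref{prop-exp}. Finally, choose a primitive $v\in N\sqrt S\,\Omega$ divisible by all three $\sigma_l$, with probability proportional to $\omega(v)$. By M\"obius inversion, the total weight of these $v$ is
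\begin{equation}\label{eq-weight}
(1+o(1))\frac{N^2}{\zeta(2)w_0^2S^2}.
\end{equation}
The values $Q_i(v)$ are positive because $w_0$ is large. They are distinct because $Q_i-Q_j$ has finitely many primitive zeros.

Fix $i\ne j$ and $f$. Let $\mathcal C_N(f)$ be the expectation of $f(Q_i(v))\overline{f(Q_j(v))}$ given $N$, and let $\mathcal C(f)=\E\,\mathcal C_N(f)$.

\subsubsection{Unstructured scales}
Put $z=N^{1/\lambda}$. Call $N$ \emph{structured} if for both $l\in\{i,j\}$ there is a Hecke character $\xi_l$ of $K_l$, of height at most $z$, with
\begin{equation}\label{eq-structured}
\sum_{z<\Nm\fp\le N^3}\frac{|f(\Nm\fp)-\xi_l(\fp)|}{\Nm\fp}\le\varepsilon.
\end{equation}

\begin{claim}\label{cl-unstructured}
The unstructured $N$ contribute $O(\varepsilon)$ to $\mathcal C(f)$.
\end{claim}

\begin{proof}
We have $f(Q_l(v))=f(\det\sigma_l)f(Q_l(\sigma_l^{-1}v))$ and $\omega(v)=\omega(\sigma_j^{-1}v)$. Replacing the condition $v\in N\sqrt S\,\Omega$ by $\sigma_j^{-1}v\in N\Omega$ costs $o(1)$. Apply Proposition~\ref{prop-exp} with $F=F_{i,N}$ and with $G$ a constant multiple of $1_{N\Omega}\,\omega\cdot f\circ Q_j$. By~\eqref{eq-weight}, we get $|\mathcal C_N(f)|\ll\varepsilon$ whenever $\|\Pi_\Delta F_{i,N}\|_2\le\varepsilon^{10}N$. The same holds with $j$ in place of $i$.

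It remains to show, for each $l$, that with probability $1-O(\varepsilon)$ either this inequality holds or $\xi_l$ exists. Let $t^*$ be the largest $t$ for which the inequality fails with conditional probability greater than $\varepsilon$; if there is none, we are done. Lemma~\ref{lem-hecke}, applied to $Y_{t^*}$, gives a character $\xi_l$ of height at most $Y$ with
$$\sum_{Y<\Nm\fp\le Y_{t^*}^{1/10}}\frac{|f(\Nm\fp)-\xi_l(\fp)|^2}{\Nm\fp}\ll_\varepsilon1.$$
For $\log_2\lambda\le t\le t^*-6$, this range contains $(Y_t^{1/\lambda},Y_t^6]$, which in turn contains $(z,N^3]$. Each prime ideal has its norm in $O_\lambda(1)$ of these intervals, and on each of them $\sum1/\Nm\fp\ll_\lambda1$. By Cauchy--Schwarz, \eqref{eq-structured} holds throughout $[Y_t,Y_{t+1})$ for all but $O_{\varepsilon,\lambda}(1)$ values $t\le t^*$. As $J$ is large, these exceptions have probability at most $\varepsilon$.
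\end{proof}

\subsubsection{Structured scales}
Let $N$ be structured, with characters $\xi_i,\xi_j$. Define a character $\psi_{l,p}$ of $(K_l\otimes\Q_p)^*$ by
$$\psi_{l,p}(x):=f(p)^{\operatorname{ord}_p\Nm x}\,\overline{\xi_l(x)},$$
omitting the first factor when $p=\infty$. Let $\psi_p$ be the character $\psi_{i,p}\otimes\overline{\psi_{j,p}}$ of $\mathbf G_p$. Hecke characters are trivial on principal ideles, so
$$f(Q_i(v))\overline{f(Q_j(v))}=\prod_{p\le\infty}\psi_p(v).$$
There is a real $\tau$ such that $\psi_\infty(xv)=e(\tau\log x)\psi_\infty(v)$ for $x>0$. Given $\sigma_1,\sigma_2,\sigma_3$, condition $\mu_p$ on $\sigma_l\mid v$ whenever $p\mid\det\sigma_l$, and put $\cI_p:=\int\psi_p\,d\mu_p$. The next claim is an instance of the Kubilius model~\cite{Ell}; compare Klurman's correlation formula~\cite{Klu}.

\begin{claim}\label{cl-euler}
Given $N$ and $\sigma_1,\sigma_2,\sigma_3$, the expectation of $f(Q_i(v))\overline{f(Q_j(v))}$ is
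$$e\big(\tau\log(N\sqrt S)\big)\,\cI_\infty\prod_{p\le z}\cI_p+O(\varepsilon).$$
\end{claim}

\begin{proof}
We compare $v$ with the model in which its components at different places are independent and follow the measures $\mu_p$. Let $d_i,d_j\le z$ be moduli of $\xi_i,\xi_j$, and put $q=(Wd_id_j\det(\sigma_1\sigma_2\sigma_3))^r$. For $p\mid q$, the class of $v$ modulo $q$ determines $\psi_p(v)$ unless $p^{r-1}\mid Q_i(v)Q_j(v)$. Fix $r=r(w_0,w,\varepsilon)$ so large that, in the model, this happens for some $p\mid q$ with probability at most $\varepsilon$. Note that $q\le z^{3r}$.

Tile $N\sqrt S\,\Omega$ by equal squares of side $\asymp N^{9/10}$. On each, $\psi_\infty$ varies by $o(1)$. Fix a square and a class modulo $q$ allowed by the construction. Among the $\asymp N^{9/5}/q^2$ vectors so specified, a proportion $o(1)$ are divisible by a rational prime above $z$. The number of primitive ones is asymptotically independent of the square and the class. So the square and the class have asymptotically the distribution of the model.

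The remaining $\psi_p(v)$, with $p\le z$ and $p\nmid q$, depend only on the \emph{pattern} of $v$: the valuations of $\alpha_i(v),\alpha_j(v)$ at the prime ideals above these $p$. Let $n$ be the corresponding divisor of $Q_i(v)Q_j(v)$. In the model $\E\log n\ll\log z$, so $n>z^{\sqrt\lambda}$ has probability $O(\lambda^{-1/2})$.

The vectors with a given pattern are obtained from certain classes modulo $qn^2$ by sifting out $p\mid Q_i(v)Q_j(v)$ for each $p\le z$ with $p\nmid qn$. This condition has density at most $4/p$. The fundamental lemma of the sieve~\cite[Chapter~6]{IK}, with level $z^{\sqrt\lambda}$, gives the expected count with relative error $O(e^{-\sqrt\lambda})$, apart from its remainder terms. If $n\le z^{\sqrt\lambda}$, these are negligible, since all moduli are at most $z^{3r+3\sqrt\lambda}\le N^{1/100}$. So the distribution of the pattern is within $O(\lambda^{-1/2})$ of the model in total variation. This proves the claim for $\psi_\infty(v)\prod_{p\le z}\psi_p(v)$.

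It remains to treat $p>z$. Since $v$ is primitive, any $\fp$ above such a prime that divides $\alpha_l(v)$ has norm $p$, and $p\le N^3$. An ideal of norm $X$ contains $\alpha_l(v)$ for $O(N^2S/X)$ of our vectors. So with probability $1-o(1)$, no such $\fp$ divides $\alpha_l(v)$ twice. If $p>N^2/S^5$, then $Q_l(v)/p\ll S^6$, and $Q_l(v)$ has no prime factor in $(S^7,z]$. This has probability $o(1)$ in the model, hence $O(\varepsilon)$ for $v$. If $z<p\le N^2/S^5$, then the lattice of vectors divisible by $\sigma_1,\sigma_2,\sigma_3$ with $\fp\mid\alpha_l(v)$ has index $\asymp S^3p$. It contains two independent vectors of length $\ll S^3\sqrt p\le N\sqrt S$, so $v$ lies in it with probability $O(1/p)$. By~\eqref{eq-structured}, we conclude that $\E|\prod_{z<p<\infty}\psi_p(v)-1|\ll\varepsilon$.
\end{proof}

\subsubsection{Putting things together}
We show that for every $f$,
\begin{equation}\label{eq-goal}
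\liminf_{w_0\to\infty}\ \liminf_{w\to\infty}\ \liminf_{\varepsilon\to0}\ \liminf_{Y\to\infty}\ \operatorname{Re}\mathcal C(f)\ge0.
\end{equation}
Here $\lambda$ and $J$ are functions of $w_0,w,\varepsilon$, chosen as above independently of $f$. Call $f$ \emph{$l$-pretentious} if some Hecke character $\xi$ of $K_l$ satisfies $\sum_\fp|f(\Nm\fp)-\xi(\fp)|^2/\Nm\fp<\infty$, the sum being over the unramified primes.

\smallskip
\noindent\emph{Case 1. $f$ is not $l$-pretentious for some $l\in\{i,j\}$.} We claim that $|\cI_\infty\prod_{p\le z}\cI_p|\le\varepsilon$ for all large structured $N$, whatever the characters and the $\sigma$'s. Suppose that this fails along a sequence $N\to\infty$. Every fixed prime is eventually coprime to $\det(\sigma_1\sigma_2\sigma_3)$. By Lemma~\ref{lem-local}(i), the characters $\psi_p$ stay in a compact set at each fixed place. By Lemma~\ref{lem-local}(ii), they are unramified at all primes above a fixed bound, except possibly at primes dividing $\det(\sigma_1\sigma_2\sigma_3)$.

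To remove this exception, we weaken the claim to what we need: \emph{for large structured $N$ and any choice of $\xi_i,\xi_j$, the product exceeds $\varepsilon$ in modulus with probability at most $\varepsilon$ over the $\sigma$'s.} By the construction of the sets $\Sigma_l$, any one prime divides $\det(\sigma_1\sigma_2\sigma_3)$ with probability $o(1)$, uniformly in the prime. So along a sequence of counterexamples, every prime is avoided by some choice of the $\sigma$'s for which the product exceeds $\varepsilon$. The preceding argument now shows that $\xi_i,\xi_j$ have bounded height. Passing to a subsequence, $\xi_l$ converges to a Hecke character $\xi$.

Let $p$ be a fixed large prime, and $\fp$ an ideal of $K_l$ of norm $p$. Under $\mu_p$, the value $\psi_p(v)$ is $1$ with probability at least $1/2$, and it is $f(p)\overline{\xi_l(\fp)}$ (or its conjugate, if $l=j$) with probability $\gg1/p$. Hence
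$$1-|\cI_p|^2\gg|f(p)-\xi_l(\fp)|^2/p.$$
The left sides have sum at most $2\log(1/\varepsilon)$. Passing to the limit on any finite set of primes, we see that $f$ is $l$-pretentious, a contradiction. Claims~\ref{cl-unstructured} and~\ref{cl-euler} now give $\mathcal C(f)=O(\varepsilon)$ for large $Y$, and~\eqref{eq-goal} follows.

\smallskip
\noindent\emph{Case 2. $f$ is $i$- and $j$-pretentious.} Fix characters $\xi_i,\xi_j$ witnessing this. By Cauchy--Schwarz, every large $N$ is structured with these same characters. Take $w_0$ so large that their conductors divide $\prod_{p\le w_0}p^{w_0}$. Call $p$ \emph{exceptional} if $f(p)\ne\xi_l(\fp)$ for some $l\in\{i,j\}$ and some unramified ideal $\fp$ of $K_l$ of norm $p$.

If $p>w_0$ is exceptional, then $\mu_p$ picks the pair $(l,\fp)$ with probability at least $1/6$. Given this choice, the mean of $\psi_p$ is the average of the first $w$ powers of a fixed unimodular number other than $1$. So $\limsup_{w\to\infty}|\cI_p|\le5/6$. If there are infinitely many exceptional primes, then $\prod_{w_0<p\le w}|\cI_p|\to0$ as $w\to\infty$, and Claim~\ref{cl-euler} gives~\eqref{eq-goal}.

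Otherwise we may assume that all exceptional primes are at most $w_0$. Then $\cI_p=1$ for every finite $p$, and $\cI_\infty\to1$ as $w_0\to\infty$. As $S$ is a fixed power of $\log N$, the average of $e(\tau\log(N\sqrt S))$ over $N$ is $1$ if $\tau=0$, and $o(1)$ otherwise. Again~\eqref{eq-goal} follows.

\smallskip
Finally, let $A\subseteq\N$. The function $x/y\mapsto\dd(A/x\cap A/y)-\dd(A)^2$ is well defined on $\Q_{>0}$, and it is positive definite, being a covariance. By Bochner's theorem there is a finite positive measure $\nu_A$ on the compact group of functions $f$ such that
$$\E\,\dd(A/x_i\cap A/x_j)-\dd(A)^2=\int\operatorname{Re}\mathcal C(f)\,d\nu_A(f).$$
Consider the sum, over the pairs $i\ne j$, of the negative parts of $\operatorname{Re}\mathcal C(f)$. It is bounded and continuous in $f$, and by~\eqref{eq-goal} its iterated upper limit is zero. By Fatou's lemma, applied four times, some choice of the parameters makes its integral against $\sum_l\nu_{A_l}$ smaller than $\delta$. This proves Theorem~\ref{thm-density}.

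\section{Concluding remarks}\label{sec-remarks}
We have proved the conjecture of Gyarmati and Ruzsa for two colours. We do not settle it for three or more.

\subsection{Three colours}
By Corollary~\ref{cor}(i), a $3$-colouring without a non-trivial monochromatic solution of $x^2+y^2=2z^2$ must give each colour density exactly $1/3$, for every multiplicative density. Pair correlations cannot by themselves exclude this. Indeed, the uniform distribution on $\{(c_1,c_2,c_3)\in\F_3^3:c_1+c_2+c_3=1\}$ is pairwise independent and never monochromatic.

\subsection{Further directions}
The use of invariant densities and compactness gives no bound on the size of the first monochromatic solution. It would be interesting to find an explicit $n$ such that every $2$-colouring of the first $n$ squares contains a monochromatic progression. One may also ask whether the threshold $1/2$ in Corollary~\ref{cor}(ii) can be replaced by $0$, which would imply the full conjecture.

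\end{document}
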